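\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title{Non existence in $C^k$ for SQG for every $k\geq 0$,\\ and the Dini threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k\geq0$ be an integer and let $\omega$ be any modulus of continuity that fails the Dini condition. We find small finite energy data in $C^{k,\omega}(\R^2)$ for which the surface quasi-geostrophic equation (SQG) has a unique weak solution on a prescribed time interval, and this solution is not $C^k$ on any open set at any positive time. In particular, SQG does not preserve continuity. For $k\geq1$ the hypothesis on $\omega$ is optimal, and such data exist near every smooth solution. For $k\geq2$ the loss is generic and we determine its largest possible size. For $k=1$ the data can be taken in $H^2$, with a solution that is nowhere $H^2$ at every positive time.
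\end{abstract}

\tableofcontents

\section{Introduction}

The SQG equation for a scalar $\theta:\R^2\times[0,T]\to\R$ is
\begin{equation}\label{SQG}
\partial_t\theta+v\cdot\nabla\theta=0,\qquad \theta(\cdot,0)=\theta_0,
\end{equation}
where, with $\Lambda=(-\Delta)^{1/2}$ and $x^\perp=(-x_2,x_1)$, the velocity is
$$v=v[\theta]=\nabla^\perp\Lambda^{-1}\theta=\mathrm{P.V.}\ \cK*\theta,\qquad \cK(x)=-\frac{x^\perp}{2\pi|x|^3}.$$
By a \emph{weak solution} we always mean a weakly continuous map $\theta:[0,T]\to L^2$ with $\theta(0)=\theta_0$ that solves $\partial_t\theta+\dv(v\theta)=0$ in distributions and satisfies $\|\theta(t)\|_{L^2}\leq\|\theta_0\|_{L^2}$ for all $t$.

The equation comes from geophysics, and its mathematical study goes back to Constantin, Majda and Tabak \cite{CMT}. Weak solutions exist for all $L^2$ data by the work of Resnick \cite{Res} and Marchand \cite{Mar}. There is local existence and uniqueness in $H^s$ for $s>2$, in $C^{k,\gamma}\cap L^2$ for $k\geq1$ and $0<\gamma<1$ (Wu \cite{Wu}), and in the critical Besov spaces $B^{1+2/p}_{p,1}$ (Wang and Jia \cite{WJ}).

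C\'ordoba and Mart\'inez-Zoroa \cite{CM} showed that this fails in $C^k$ for integers $k\geq2$. They constructed small data in $C^k$ whose solution has infinite $C^k$ norm at all times in $(0,T]$. Their data consist of smooth pieces placed farther and farther apart, and the norm diverges at spatial infinity. At the critical level, Elgindi and Masmoudi \cite{EM} proved mild ill-posedness in $W^{1,\infty}$ near a stationary solution. Norm inflation in $H^2$ and non existence in $L^\infty_tH^2$ were proved in \cite{CM}, where an adaptation to $W^{1,\infty}$ is sketched, and on the torus by Jeong and Kim \cite{JK}, who also treat $W^{1,\infty}$. These critical results exclude a uniform bound on a time interval, rather than regularity at each time. Below $H^2$, loss of regularity is obtained in \cite{CM}, by C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski \cite{CMO}, and by Chen, Miao and Xie \cite{CMX}. Cozzi, Harrison and Radke \cite{CHR} recently proved strong ill-posedness in $W^{k,1}$ for $k\geq3$.

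The purpose of this paper is to extend the $C^k$ theorem of \cite{CM} to the whole range $k\geq0$, with a loss that occurs in every open set, and to find for $k\geq1$ exactly how much extra regularity prevents it. We are not aware of an earlier example of continuous data for \eqref{SQG} with no continuous weak solution. The 2D Euler equation behaves differently, since bounded, integrable and continuous vorticity stays continuous; see Shikh Khalil \cite{SK} for the fate of particular moduli of continuity in that case.

\subsection{The main theorems}

A \emph{modulus} is a continuous, concave, nondecreasing function $\omega\not\equiv0$ on $[0,\infty)$ with $\omega(0)=0$. It is \emph{Dini} if $\int_0^1\omega(r)\frac{dr}{r}<\infty$. We set
$$\|f\|_{C^{k,\omega}}=\|f\|_{C^k}+\sup_{x\neq x'}\frac{|D^kf(x)-D^kf(x')|}{\omega(|x-x'|)}.$$
A function is \emph{nowhere $C^k$} if there is no open ball on which it agrees almost everywhere with a $C^k$ function.

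\begin{theorem}\label{main} (Non existence in $C^k$, $k\geq0$)
Let $k\geq0$ be an integer, let $\omega$ be a modulus that is not Dini, and let $c_0,T>0$. There is $\theta_0$ with $\|\theta_0\|_{L^2}+\|\theta_0\|_{C^{k,\omega}}\leq c_0$ for which \eqref{SQG} has exactly one weak solution on $[0,T]$, and $\theta(t)$ is nowhere $C^k$ for every $t\in(0,T]$.
\end{theorem}

For $k\geq1$ this is the typical behaviour. Write $H^\infty=\bigcap_sH^s$, call a solution \emph{smooth} if it belongs to $C([0,T];H^\infty)$, and let $\mathcal S_T$ be the set of data of smooth solutions on $[0,T]$.

\begin{theorem}\label{generic} (Generic non existence in $C^k$, $k\geq1$, and in $H^2$)
Let $k\geq1$, $T>0$, and let $\omega$ be a modulus that is not Dini. Let $Y$ be a Banach space, continuously embedded in $L^2$, in which $H^\infty$ is dense and
$$\|f\|_Y\leq C\big(\|f\|_{H^{k+1}}+\|f\|_{C^{k,\omega}}\big)\qquad\text{for }f\in H^\infty .$$
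For all $\theta_0$ in a dense $G_\delta$ subset of the closure of $\mathcal S_T$ in $Y$, there is exactly one weak solution on $[0,T]$, and
$$D^k\theta(t)\notin L^\infty(B)\qquad\text{for every ball $B$ and every }t\in(0,T].$$
If $k=1$, then also $\theta(t)\notin H^2(B)$ for all such $B$ and $t$.
\end{theorem}

\begin{corollary}\label{cor}
Let $k\geq2$, and assume in addition that $Y$ embeds in $C^k$. For instance, $Y$ may be the space of $L^2\cap C^k$ functions whose derivatives up to order $k$ vanish at infinity. Then for a residual set of $\theta_0\in Y$, the classical $C^{1,1/2}$ solution is nowhere $C^k$ at every positive time in its maximal interval of existence.
\end{corollary}

The last theorem shows that the hypothesis on $\omega$ cannot be weakened when $k\geq1$, and it measures the loss when $k\geq2$. Here $S_N$ is a smooth projection on frequencies $|\xi|\lesssim2^N$, and
$$\omega_j=\omega(2^{-j}),\qquad \Omega_N=\sum_{j=0}^N\omega_j .$$
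Thus $\omega$ is Dini exactly when $\Omega_N$ is bounded.

\begin{theorem}\label{sharp} (The threshold and the size of the loss)
Let $\theta_0\in L^2\cap C^{k,\omega}$.
\begin{enumerate}
\item[(a)] If $k\geq1$ and $\omega$ is Dini, then for some $T>0$ there is a unique weak solution, and it belongs to $C([0,T];C^k)$.
\item[(b)] If $k\geq2$ and $\omega$ is arbitrary, then for some $T>0$ there is a unique weak solution, and $\|S_ND^k\theta(t)\|_{L^\infty}\leq C\,\Omega_N$ for all $N\geq0$ and $t\in[0,T]$.
\item[(c)] For every $k\geq2$, every $\omega$ and every $T>0$ there are arbitrarily small data in $L^2\cap C^{k,\omega}$ and constants $c,C>0$ such that $\|S_ND^k\theta(t)\|_{L^\infty}\geq c\,t\,\Omega_N-C$ for all $N\geq0$ and $t\in[0,T]$.
\end{enumerate}
\end{theorem}

Parts (a) and (b) follow from standard Littlewood--Paley estimates (compare \cite{WJ}), and we include the short proof. With Theorem \ref{main} they give, for every $k\geq1$: \emph{all data in $L^2\cap C^{k,\omega}$ have a local $C^k$ solution if and only if $\omega$ is Dini.}

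\begin{remark}
Two questions are left open. For $k=0$ we do not decide whether Dini or H\"older data can lose continuity. For $k=1$ we prove no upper bound on the size of the loss.
\end{remark}

\subsection{The strategy of the proof}

Ill-posedness in integer $C^k$ spaces for the Euler equations is due to Bourgain and Li \cite{BL} and to Elgindi and Masmoudi \cite{EM}. For SQG, the mechanism found in \cite{CM} is that the gradient of a radial background makes a Hilbert transform act on a fast perturbation. On a general background, a wave with frequency $\xi$ placed at the particle $a$ is transported and acquires the phase
\begin{equation}\label{phase}
\Phi(t,\xi)=\big(\nabla\theta_0(a)\cdot\xi^\perp\big)\int_0^t\frac{ds}{|DX(s,a)^{-T}\xi|},
\end{equation}
where $X$ is the flow. This is geometric optics for linearized SQG (see Friedlander and Shvydkoy \cite{FS}). Formula \eqref{phase}, and the choice of $\xi$ almost parallel to $\nabla\theta_0(a)$ to keep the phase small, appear in \cite{CHR}.

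We prove a nonlinear version of this description, valid along each trajectory and for each dyadic frequency, with errors that can be summed over the frequencies. We then perturb a smooth solution by waves whose $k$-th derivatives have size $\sigma_l\leq\omega_l$ at frequency $2^l$ and vanish at $a$. At time $t$ these derivatives add up, at the particle, to about $\sin\Phi\sum\sigma_l$. This can be made large exactly when $\omega$ is not Dini. When $k=1$ the perturbation also creates a large velocity gradient, which could shorten the lifespan. We take the waves almost parallel, so that this gradient is almost a shear and hardly deforms them.

To pass from norm inflation to non existence we combine Baire's theorem with weak--strong stability, which gives uniqueness as well. This way of obtaining generic uniqueness is used by Galeati \cite{Gal} for the 2D Euler equation.

The case $k=0$ needs another argument. The $C^0$ norm cannot inflate, and the gradients involved are unbounded. We place thin parallel jets in the data. They have vanishing amplitude but a fixed speed, so each one displaces the background by a fixed amount, and a discontinuity forms where they accumulate. To control the solution we use analyticity along the jets and a Cauchy--Kowalevski theorem, as Fefferman and Rodrigo \cite{FR} did for one almost-sharp front. We do this in an algebra that is preserved by singular integrals and contains discontinuous functions.

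Section 2 contains the estimates along trajectories. Section 3 treats $k\geq1$ and $H^2$. Section 4 treats $k=0$ and is independent of Sections 2 and 3.

\subsection{Notation}

We write $\|\cdot\|_p$ for the $L^p$ norm and normalize the Fourier transform by $f(x)=\int e^{ix\cdot\xi}\hat f(\xi)d\xi$. The symbol of $v[\cdot]$ is $i\xi^\perp/|\xi|$. Matrices carry the operator norm, $(\nabla v)_{pq}=\partial_qv_p$ and $(a\otimes b)_{pq}=a_pb_q$. The flow of $v$ is $X(t,a)$. Bars denote objects attached to a solution $\bar\theta$. For a ball $B$, the concentric ball with $\lambda$ times its radius is $\lambda B$.

Fix a smooth, radially nonincreasing $\chi$ equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. Put $\varphi(\xi)=\chi(\xi)-\chi(2\xi)\geq0$, $S_j=\chi(2^{-j}D)$ and $\Delta_j=\varphi(2^{-j}D)$ for $j\in\mathbb Z$. We often use that $\omega(r)/r$ is nonincreasing. We also use the classical fact that $H^\infty$ data have a smooth solution, which can be continued as long as $\|\nabla\theta\|_\infty+\|\nabla v\|_\infty$ stays bounded \cite{CMT}.

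\subsection{Uniqueness of weak solutions}

All our uniqueness statements come from the following standard lemma.

\begin{lemma}\label{ws}
(a) Let $\theta,\bar\theta$ be weak solutions on $[0,T]$ with $\|\nabla\bar\theta(t)\|_\infty\leq L$. Then
$$\|\theta(t)-\bar\theta(t)\|_2\leq e^{Lt}\|\theta_0-\bar\theta_0\|_2 .$$
(b) Let $\theta^n$ be weak solutions on $[0,T]$ with $\|\nabla\theta^n(t)\|_\infty\leq L_n$ and $e^{L_nT}\|\theta_0^n-\theta_0\|_2\to0$. Then $\theta^n$ converges in $C([0,T];L^2)$ to a weak solution with datum $\theta_0$. It is the only one on $[0,T]$ or on any shorter interval $[0,T']$.
\end{lemma}

\begin{proof}
The function $\bar\theta$ is bounded, $\partial_t\bar\theta\in L^\infty_tL^2$, and $\bar\theta^2\in L^\infty_tH^1$. Hence $\|\bar\theta\|_2$ is constant. After truncation and mollification, $\bar\theta$ can be used as a test function, and
$$\frac{d}{dt}\int\theta\bar\theta=\int\theta\,(v-\bar v)\cdot\nabla\bar\theta=\int(\theta-\bar\theta)(v-\bar v)\cdot\nabla\bar\theta .$$
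Since $\|\theta(t)\|_2\leq\|\theta_0\|_2$, we get $\|\theta(t)-\bar\theta(t)\|_2^2\leq\|\theta_0-\bar\theta_0\|_2^2+2L\int_0^t\|\theta-\bar\theta\|_2^2$, which gives (a).

For (b), compare $\theta^n$ and $\theta^{n'}$ using the smaller of $L_n,L_{n'}$. The sequence is Cauchy in $C([0,T];L^2)$, and its limit is a weak solution. By (a), it converges to every weak solution with datum $\theta_0$.
\end{proof}

\section{Frequency estimates along trajectories}

\subsection{Upper bounds}

For a smooth solution put $c_j(t)=2^j\|\Delta_j\theta(t)\|_\infty$, $j\in\mathbb Z$.

\begin{lemma}\label{env}
If $\|\nabla\theta\|_\infty+\|\nabla v\|_\infty\leq M$ on $[0,T]$, then, term by term,
$$c(t)\leq e^{Mt\mathcal L}c(0),\qquad\text{where }\ (\mathcal Lc)_j=C\sum_{l\geq j-5}4^{j-l}c_l$$
and $C$ is absolute. In particular, suppose that $c(0)\leq d$ for a positive nonincreasing sequence $d$ with $d_j\leq Rd_{j+1}$. Then $c(t)\leq e^{C_RMt}d$.
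\end{lemma}

\begin{proof}
Apply $\Delta_j$ to the paraproduct decomposition
$$v\cdot\nabla\theta=\sum_lS_{l-4}v\cdot\nabla\Delta_l\theta+\sum_l\Delta_lv\cdot\nabla S_{l-4}\theta+\dv\sum_{|l-l'|\leq3}\Delta_{l'}v\,\Delta_l\theta .$$
In the first two sums only $|l-j|\leq2$ contributes. We have $\|[\Delta_j,f]\|_{L^\infty\to L^\infty}\leq C2^{-j}\|\nabla f\|_\infty$ and $\|\Delta_lv\|_\infty\leq C\min(2^{-l}M,\|\Delta_l\theta\|_\infty)$. So these two sums give $S_jv\cdot\nabla\Delta_j\theta$ with an error at most $CM\sum_{|l-j|\leq2}\|\Delta_l\theta\|_\infty$. The third gives at most $CM\sum_{l\geq j-5}2^{j-l}\|\Delta_l\theta\|_\infty$.

Integrating along the flow of $S_jv$ yields $c(t)\leq c(0)+M\int_0^t\mathcal Lc$. We iterate this inequality in $\ell^\infty(\mathbb Z)$. The last assertion follows from $\mathcal Ld\leq C_Rd$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp} (a) and (b)]
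Let $d_j=2^{-j(k-1)}\omega_j$ for $j\geq0$ and $d_j=d_0$ for $j<0$. The data $S_n\theta_0\in H^\infty$ satisfy $c_j(0)\leq C\min(d_j,2^j)$ uniformly in $n$. Under either hypothesis this bound is summable. Now $\|\nabla\theta\|_\infty+\|\nabla v\|_\infty\leq C\|c\|_{\ell^1}$, and $\mathcal L$ is bounded on $\ell^1$. Lemma \ref{env} and a continuity argument give a time $T$ and a bound $M$ independent of $n$.

By Lemma \ref{ws}, the solutions converge in $C([0,T];L^2)$ to the unique weak solution $\theta$. By Lemma \ref{env}, $\|\Delta_jD^k\theta(t)\|_\infty\leq C\omega_j$ for $j\geq0$. Summing in $j$ proves both statements.
\end{proof}

\subsection{The evolution of one dyadic block}

Let $\theta$ be a smooth solution on $[0,T]$, and let $x(t)=X(t,b)$ be a trajectory. Take any continuous trace-free matrix $V(t)$ and any continuous vector $g(t)$ with $|V|+|g|\leq M$. They will approximate $\nabla v$ and $\nabla\theta$ near $x(t)$. Define
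\begin{equation}\label{symbols}
A'=VA,\quad A(0)=I,\qquad\eta(t,\xi)=A(t)^{-T}\xi,\qquad\Phi(t,\xi)=\int_0^tg(s)\cdot\frac{\eta(s,\xi)^\perp}{|\eta(s,\xi)|}\,ds .
\end{equation}
The phase $\Phi$ is odd and homogeneous of degree zero in $\xi$. For $r>0$, the rescaled errors of the approximation are
$$\tilde\theta(y,t)=\frac{\theta(x(t)+ry,t)-\theta(x(t),t)}{r}-g(t)\cdot y,\qquad\tilde v(y,t)=\frac{v(x(t)+ry,t)-v(x(t),t)}{r}-V(t)y .$$

\begin{lemma}\label{block}
Suppose that for each $t$ there is a polynomial vector field $P_t(y)$ with $|\tilde\theta\tilde v-P_t|\leq E(1+|y|)^n$. Then for $m\in C_c^\infty(\R^2\setminus\{0\})$ and $t\in[0,T]$,
\begin{equation}\label{formula}
\Big|\,m(rD)\theta\,(x(t),t)-\int m(r\eta(t,\xi))\,e^{-i\Phi(t,\xi)}e^{ib\cdot\xi}\,\hat\theta_0(\xi)\,d\xi\,\Big|\leq CrE,
\end{equation}
where $C$ depends only on $m,n,M,T$.
\end{lemma}

\begin{proof}
The function $\Theta(y,s)=r^{-1}\theta(x(s)+ry,s)$ is transported by $Vy+\tilde v$. Since $\nabla\Theta=g+\nabla\tilde\theta$ and $\dv\tilde v=0$,
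$$\partial_s\Theta+Vy\cdot\nabla\Theta+g\cdot\tilde v=-\dv(\tilde\theta\tilde v).$$
The field $\tilde v$ differs from $v[\Theta]$ by an affine function. Therefore, on $\zeta\neq0$,
$$\partial_s\hat\Theta-V^T\zeta\cdot\nabla_\zeta\hat\Theta+i\frac{g\cdot\zeta^\perp}{|\zeta|}\hat\Theta=-\big(\dv(\tilde\theta\tilde v-P_s)\big)^\wedge .$$
Fix $t$ and define $m_s$ by $m_s(\eta(s,\xi))=m(\eta(t,\xi))e^{-i\Phi(t,\xi)+i\Phi(s,\xi)}$. As $\partial_s\eta=-V^T\eta$ and $V$ is trace-free, $m_s$ solves the transposed homogeneous equation. Hence
$$\frac{d}{ds}\,m_s(D)\Theta\,(0,s)=-m_s(D)\dv(\tilde\theta\tilde v-P_s)\,(0,s).$$
The symbols $m_s$ are supported in a fixed annulus and have uniformly bounded derivatives. Their kernels are thus bounded in the Schwartz class, and the right side is at most $CE$. Integrate over $[0,t]$ and multiply by $r$.
\end{proof}

If $V=\nabla v(x(t),t)$ and $g=\nabla\theta(x(t),t)$, we call $\eta$ and $\Phi$ the \emph{exact symbols} at $b$. In that case $A=DX(t,b)$, $g=A^{-T}\nabla\theta_0(b)$ and $\det A=1$, so $\Phi$ is given by \eqref{phase} with $a=b$.

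\begin{lemma}\label{stab}
Let $k\geq2$, and let $\bar\theta$ be a weak solution on $[0,T]$ that is bounded in $C^{1,1/2}$. Let $\theta^n_0\in H^\infty$ be bounded in $C^k$ and converge to $\bar\theta_0$ in $L^2$. Then $\theta_0^n\in\mathcal S_T$ for large $n$, and $\theta^n\to\bar\theta$, $v^n\to\bar v$ in $C^1$, uniformly on $[0,T]$.

Moreover, with the exact symbols of $\theta^n$, the left side of \eqref{formula} is at most $Cr^{k+1/2}$ for $0<r\leq1$, uniformly in $n$, $b$ and $t$.
\end{lemma}

\begin{proof}
Let $M=1+\sup_t(\|\nabla\bar\theta\|_\infty+\|\nabla\bar v\|_\infty)$. Consider an interval $[0,T']$ on which $\|\nabla\theta^n\|_\infty+\|\nabla v^n\|_\infty\leq M$. Lemma \ref{env} with $d_j=\min(1,2^{-j(k-1)})$, together with the $L^2$ bound, shows that $\theta^n$ and $v^n$ are bounded there in $C^{k-1,3/4}$. They converge in $L^2$ by Lemma \ref{ws}, and hence in $C^1$ by interpolation, uniformly in $T'$. For large $n$ the bound $M$ is therefore never reached, and we may take $T'=T$.

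By Taylor's theorem, each of $\tilde\theta$ and $\tilde v$ is the sum of a polynomial bounded by $Cr(1+|y|)^k$ and a remainder bounded by $Cr^{k-5/4}(1+|y|)^k$. So Lemma \ref{block} applies with $E=C(r^{k-1/4}+r^{2k-5/2})\leq Cr^{k-1/2}$.
\end{proof}

\section{Strong ill-posedness and non existence in $C^k$, $k\geq1$, and in $H^2$}

\subsection{The perturbation}

Fix $k\geq1$, a modulus $\omega$, a smooth solution $\bar\theta$ on $[0,T]$, and a point $a$ with $\nabla\bar\theta_0(a)\neq0$. Let $\bar\eta,\bar\Phi$ be the exact symbols of $\bar\theta$ at $a$. Choose a unit vector $e$ for which $\nabla\bar\theta_0(a)\cdot e^\perp$ is positive and small. By \eqref{phase},
\begin{equation}\label{direction}
ct\leq\bar\Phi(t,e)\leq1\qquad\text{for }0\leq t\leq T,\quad\text{with }c>0 .
\end{equation}
Fix a real function $p\in C_c^\infty(1,2)$ with $\int p=1$ and $\int sp(s)ds=0$, and put $C_*=\|p\|_1$. For $0<\kappa<1/2$, let $\nu$ be a smooth probability density on the unit circle, supported in $|\xi-e|<\kappa$. Define the Schwartz function
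$$\phi(x)=\int_{S^1}\int_1^2\re\big(i^{1-k}e^{isx\cdot\xi}\big)\,s^{-k}p(s)\nu(\xi)\,ds\,d\xi .$$
Given $J\geq0$, we consider finitely supported sequences $(\sigma_l)_{l\geq J}$ with $0\leq\sigma_l\leq\omega_l$, and the data
\begin{equation}\label{w}
\theta_0=\bar\theta_0+w,\qquad w(x)=\sum_{l\geq J}\sigma_l\,2^{-lk}\phi(2^l(x-a)).
\end{equation}
Let $\mu_l$ be the image of $p(s)\nu(\xi)\,ds\,d\xi$ under $(s,\xi)\mapsto2^ls\xi$, and let $\mu=\sum\sigma_l\mu_l$. This signed measure has mass $\sum\sigma_l$ and total variation $C_*\sum\sigma_l$. For any symbol with $q(-\xi)=\overline{q(\xi)}$,
\begin{equation}\label{mu}
\int q(\xi)e^{ib\cdot\xi}\hat w(\xi)\,d\xi=\int\re\big(i^{1-k}q(\xi)e^{i(b-a)\cdot\xi}\big)|\xi|^{-k}d\mu(\xi).
\end{equation}

\begin{lemma}\label{small}
We have $D^kw(a)=0$. If $\sigma_l\leq\eps\omega_l$ for all $l$, then
$$\|w\|_{C^{k,\omega}}\leq C\eps,\qquad\|w\|_{H^{k+1}}\leq C\|\sigma\|_{\ell^2},\qquad\|w\|_2\leq C\omega_J2^{-J(k+1)},$$
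where $C$ depends only on $\phi$ and $\omega$.
\end{lemma}

\begin{proof}
The last two bounds follow by scaling, since the terms of $w$ have disjoint Fourier supports. For the first, take $a=0$. The tensor
$$G(x)=D^k\phi(x)=-\iint\sin(sx\cdot\xi)\,\xi^{\otimes k}p(s)\nu(\xi)\,ds\,d\xi$$
vanishes at $0$ together with its gradient. Thus $|G(x)|+|x||\nabla G(x)|\leq C\min(|x|^2,|x|^{-1})$. Also $\omega_l\leq\omega(1)$ and $\omega_l\leq\omega(|x|)\max(1,(2^l|x|)^{-1})$. It follows that $f=D^kw$ satisfies
$$|f(x)|+|x||\nabla f(x)|\leq C\eps\min(\omega(|x|),\omega(1)).$$
To estimate $|f(x)-f(x')|$ by $C\eps\omega(|x-x'|)$, use the bound on $f$ if $|x-x'|\geq|x|/2$ and the bound on $\nabla f$ otherwise. The lower derivatives of $w$ are bounded by geometric series.
\end{proof}

\subsection{Growth in $C^k$ for $k\geq2$}

\begin{lemma}\label{growk}
Let $k\geq2$ and fix $\kappa$ small enough. For $J$ large, the solution with datum \eqref{w} is smooth on $[0,T]$ and
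$$|S_ND^k\theta(X(t,a),t)|\geq c\,t\sum_{l\leq N}\sigma_l-C\qquad\text{for }N\geq0,\ t\in[0,T],$$
with $c,C>0$ independent of $\sigma$, $J$ and $N$. As $J\to\infty$, we have $\theta\to\bar\theta$ and $v\to\bar v$ in $C^1$, uniformly in $t$ and $\sigma$.
\end{lemma}

\begin{proof}
Existence and convergence follow from Lemmas \ref{stab} and \ref{small}. Let $\eta,\Phi$ be the exact symbols of $\theta$ at $a$. Apply Lemma \ref{stab} with $m(\xi)=(i\xi)^{\otimes k}\varphi(\xi)$ and $r=2^{-j}$. It determines $\Delta_jD^k\theta(X(t,a),t)$ up to an error $C2^{-j/2}$.

Sum over $1\leq j\leq N$. The term $S_0D^k\theta$ and the contribution of $\bar\theta_0$ are bounded. By \eqref{mu},
\begin{align*}
S_ND^k\theta(X(t,a),t)&=\int\big(\chi(2^{-N}\eta)-\chi(\eta)\big)\sin\Phi\,\frac{\eta^{\otimes k}}{|\xi|^k}\,d\mu+O(1)\\
&=\Big(\sum_{l\leq N}\sigma_l\Big)\int_{S^1}\sin\Phi(t,\xi)\,\eta(t,\xi)^{\otimes k}\,\nu(\xi)\,d\xi+O(1).
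\end{align*}
The second line holds because $|\eta|$ is comparable to $|\xi|$. Indeed, the cutoff equals $1_{\{l\leq N\}}$ on the support of $\mu_l$, except for a bounded number of indices $l$.

By \eqref{direction} and the $C^1$ convergence, $\sin\Phi(t,\xi)\geq ct$ on the support of $\nu$ when $\kappa$ is small and $J$ is large. Finally, contract the tensor with $(A(t)e)^{\otimes k}$ and use $\eta\cdot Ae=\xi\cdot e\geq1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp} (c)]
Take a small nonzero radial $\bar\theta_0\in C_c^\infty$, which is a stationary solution. Fix $\eps$ small and $J$ large, and let $\sigma_l=\eps\omega_l$ for $J\leq l\leq N'$. As $N'\to\infty$, the data converge in $L^2$ to a small element of $L^2\cap C^{k,\omega}$. The solutions are uniformly Lipschitz, so by Lemma \ref{ws} they converge in $L^2$ to the unique weak solution. For each fixed $N$, the lower bound of Lemma \ref{growk} on $\|S_ND^k\theta(t)\|_\infty$ passes to the limit.
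\end{proof}

\subsection{Growth in the critical space $C^1$}

When $k=1$ the gradient of $v[w]$ has size $\sum\sigma_l$, and Lemma \ref{stab} is no longer available. We apply Lemma \ref{block} with a different $V$ and $g$ at each frequency.

\begin{lemma}\label{grow1}
Let $k=1$ and $K>0$. Take $\kappa$ small enough and then $J$ large enough. Whenever $\sum\sigma_l=K$, the solution with datum \eqref{w} is smooth on $[0,T]$, and
$$\big|\nabla\theta(X(t,a),t)-\nabla\bar\theta(\bar X(t,a),t)-K\sin\bar\Phi(t,e)\,\bar\eta(t,e)\big|\leq1\qquad\text{for }t\in[0,T].$$
Moreover, $v\to\bar v$ uniformly as $J\to\infty$.
\end{lemma}

\begin{proof}
Put $\bar M=\sup_t(\|\nabla\bar\theta\|_\infty+\|\nabla\bar v\|_\infty)$ and $M=\bar M+2C_*Ke^{\bar MT}+2$. The bound
\begin{equation}\label{boot}
\|\nabla\theta\|_\infty+\|\nabla v\|_\infty\leq M
\end{equation}
holds strictly at $t=0$. We assume it on $[0,T']\subset[0,T]$ and improve it.

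Below, $C$ may depend on $\bar\theta$, $T$ and $K$, but not on $\kappa$ or $J$. We write $o(1)$ for quantities that tend to $0$ as $J\to\infty$ with $\kappa$ fixed, and $\delta$ for any bound of the form $C\kappa+o(1)$. All estimates are uniform in $\sigma$, in $t\leq T'\leq T$ and in the trajectory considered.

\emph{Step 1: low frequencies and error terms.} By Lemmas \ref{ws} and \ref{small}, $\|\theta-\bar\theta\|_2=4^{-J}o(1)$. Bernstein's inequality, and interpolation with \eqref{boot}, give
\begin{equation}\label{low}
S_J\nabla\theta=\nabla\bar\theta+o(1),\qquad S_J\nabla v=\nabla\bar v+o(1),\qquad v=\bar v+o(1)
\end{equation}
in $L^\infty$. Let $\eps_j=\sum_l2^{-|j-l|}\sup_{t\leq T'}c_l(t)$. By Lemma \ref{env}, $(\eps_j)$ is bounded by the convolution of $c(0)$ with a fixed $\ell^1$ sequence. The part of $c(0)$ due to $\bar\theta_0$ is a fixed $\ell^2$ sequence. The part due to $w$ has $\ell^2$ norm at most $C\|\sigma\|_{\ell^2}\leq C(K\omega_J)^{1/2}$. Hence
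\begin{equation}\label{square}
\sum_{j>J}\eps_j^2=o(1).
\end{equation}

\emph{Step 2: the blocks along a trajectory.} Fix any trajectory $x(t)=X(t,b)$. For $j\geq J$ set
$$V_j(t)=S_j\nabla v(x(t),t),\qquad g_j(t)=S_j\nabla\theta(x(t),t),$$
and define $A_j,\eta_j,\Phi_j$ by \eqref{symbols}. Take $r=2^{-j}$. Use Taylor's theorem on the blocks $l\leq j$ and the supremum norm on the blocks $l>j$. This gives $|\tilde\theta|+|\tilde v|\leq C\eps_j(1+|y|)^2$, so Lemma \ref{block} applies with $E=C\eps_j^2$.

Put $\Psi_j=\Phi_j(t,\xi)-(b-a)\cdot\xi$. For $j>J$, \eqref{formula} and \eqref{mu} give
\begin{align*}
g_j-g_{j-1}&=\int\varphi(2^{-j}\eta_j)\sin\Psi_j\,\frac{\eta_j}{|\xi|}\,d\mu+\text{error},\\
V_j-V_{j-1}&=-\int\varphi(2^{-j}\eta_j)\cos\Psi_j\,\frac{\eta_j^\perp\otimes\eta_j}{|\eta_j||\xi|}\,d\mu+\text{error}.
\end{align*}
Each error consists of $O(\eps_j^2)$ and the contribution of $\bar\theta_0$. By \eqref{square} and the smoothness of $\bar\theta_0$, their absolute values sum to $o(1)$.

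For a given $\xi$, the factor $\varphi(2^{-j}\eta_j)$ vanishes unless $C^{-1}|\xi|\leq2^j\leq C|\xi|$. Also $|A_j-A_{j-1}|\leq C\eps_j=o(1)$. So in this bounded range of indices we can replace all $\eta_j$ by a single one, at the cost of $o(1)$. Therefore
\begin{equation}\label{partition}
\sum_{j>J}\varphi(2^{-j}\eta_j)\leq1+o(1),\qquad\sum_{j>J}\varphi(2^{-j}\eta_j)=1+o(1)\quad\text{if }|\xi|\geq C2^J .
\end{equation}
Define $n_j(t)=\eta_j(t,e)$, and define real numbers $\alpha_j,\beta_j$ by $\beta_j+i\alpha_j=\int\varphi(2^{-j}\eta_j)e^{i\Psi_j}d\mu$. By \eqref{partition}, both $\sum|\alpha_j|$ and $\sum|\beta_j|$ are at most $C_*K+o(1)$. On the support of $\mu$ we have $|\xi/|\xi|-e|\leq\kappa$. Summing the blocks and using \eqref{low}, we obtain
\begin{equation}\label{sums}
g_j=\nabla\bar\theta+\sum_{J<l\leq j}\alpha_ln_l+O(\delta),\qquad V_j=\nabla\bar v-\sum_{J<l\leq j}\beta_l\frac{n_l^\perp\otimes n_l}{|n_l|}+O(\delta),
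\end{equation}
where $\nabla\bar\theta$ and $\nabla\bar v$ are evaluated at $(x(t),t)$.

\emph{Step 3: the waves stay parallel.} Let $n$ solve $n'=-\nabla\bar v(x(t),t)^Tn$ with $n(0)=e$, so that $|n|\leq e^{\bar MT}$. Put $d(t)=\sup_{j>J}|n_j-n|$. We have $n_j'=-V_j^Tn_j$, and
$$\big|(n_l^\perp\otimes n_l)^Tn_j\big|=|n_l|\,\big|n_l^\perp\cdot(n_j-n_l)\big|\leq2|n_l|^2d .$$
So \eqref{sums} gives $d(t)\leq\delta+C\int_0^td$, and hence $d\leq\delta$. We may therefore replace every $n_l$ by $n$ in \eqref{sums}.

Let $j\to\infty$. As the trajectory was arbitrary,
$$\|\nabla\theta\|_\infty+\|\nabla v\|_\infty\leq\bar M+2C_*Ke^{\bar MT}+\delta\leq M-1$$
for $\kappa$ small and $J$ large. This improves \eqref{boot}. Thus the solution is smooth on $[0,T]$, and the estimates above hold with $T'=T$.

\emph{Step 4: the trajectory of $a$.} Take $b=a$. By \eqref{low}, $x(t)=\bar X(t,a)+o(1)$ and $n=\bar\eta(t,e)+o(1)$. By Step 3, $g_j-\nabla\bar\theta$ is parallel to $n$ up to $O(\delta)$, so it contributes only $O(\delta)$ to the phase. Hence $\Psi_j=\bar\Phi(t,e)+O(\delta)$ on the support of $\mu$.

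The region $|\xi|\leq C2^J$ has $|\mu|$-measure at most $C\omega_J=o(1)$. So \eqref{partition} gives $\sum_{j>J}\alpha_j=K\sin\bar\Phi(t,e)+O(\delta)$. Letting $j\to\infty$ in \eqref{sums} finishes the proof.
\end{proof}

\subsection{Strong ill-posedness near every smooth solution}

\begin{theorem}\label{inflation}
Let $k\geq1$, and let $\omega$ be a modulus that is not Dini. Let $\bar\theta_0\in\mathcal S_T$, let $B$ be a ball, and let $\eps,M>0$ and $0<\tau<T$. There is $\theta_0\in\mathcal S_T$ with
$$\|\theta_0-\bar\theta_0\|_{H^{k+1}}+\|\theta_0-\bar\theta_0\|_{C^{k,\omega}}<\eps$$
such that, for all $t\in[\tau,T]$,
\begin{equation}\label{large}
\|D^k\theta(t)\|_{L^\infty(B)}>M,\qquad\text{and if $k=1$ also}\quad\|\Delta\theta(t)\|_{L^2(B)}>M .
\end{equation}
\end{theorem}

\begin{proof}
The norms in \eqref{large}, with the value $+\infty$ allowed, are lower semicontinuous on $L^2$. So \eqref{large} defines an open subset of $L^2$. Suppose a smooth solution lies in this set on a compact time interval. By compactness and Lemma \ref{ws}, so does every weak solution whose datum is close enough in $L^2$.

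Let $\varrho$ be the radius of $B$. Cover $[\tau,T]$ by finitely many closed subintervals of length at most $\varrho/(4\sup_t\|\bar v\|_\infty+4)$. It suffices to obtain \eqref{large} on one such interval $I$, by a perturbation that is arbitrarily small in $H^{k+1}\cap C^{k,\omega}$ and changes the velocity arbitrarily little in $L^\infty$. We can then treat the intervals one after another, each time keeping what has already been achieved.

Let $a$ be the particle that is at the centre of $B$ at the first instant of $I$. It stays in $\frac14B$ during $I$. By Lemma \ref{stab}, we can add to $\bar\theta_0$ a small multiple of a fixed test function and assume that $\nabla\bar\theta_0(a)\neq0$, with the particle staying in $\frac13B$.

Choose $K$ large, then $\kappa$ as in Lemma \ref{growk} or \ref{grow1}, then $\eps'$ small, and finally $J$ large. Since $\omega$ is not Dini, there is a finitely supported $(\sigma_l)_{l\geq J}$ with $0\leq\sigma_l\leq\eps'\omega_l$ and $\sum\sigma_l=K$. By Lemma \ref{small}, the norm of $w$ in $H^{k+1}\cap C^{k,\omega}$ is at most $C(\eps'+(K\omega_J)^{1/2})$, which is as small as we wish. The new solution satisfies
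$$X(t,a)\in\tfrac12B,\qquad|D^k\theta(X(t,a),t)|\geq cK\tau-C\qquad\text{for }t\in I,$$
with $c,C$ independent of $K$. For $k\geq2$ this follows by letting $N\to\infty$ in Lemma \ref{growk}. For $k=1$ it follows from Lemma \ref{grow1} and \eqref{direction}. This proves the first inequality in \eqref{large}.

Now let $k=1$. We have $\nabla\theta(X(t,a),t)=DX(t,a)^{-T}\nabla\theta_0(a)$, and $\nabla\theta_0(a)$ was not changed by $w$. Let $e'$ be its direction. Given any $R$, a large $K$ gives $|DX(t,a)^{-T}e'|>R$ on $I$. Rename this solution $\bar\theta$. By continuity there is a ball $U$ around $a$ such that
$$|D\bar X(t,b)^{-T}e'|\geq R,\qquad\bar X(t,b)\in\tfrac23B\qquad\text{for }b\in U,\ t\in I .$$
Take $\psi\in C_c^\infty(U)$ with $\|\psi\|_2=R^{-1}$, and add to the datum
$$w_\lambda(x)=\lambda^{-2}\psi(x)\cos(\lambda e'\cdot x).$$
As $\lambda\to\infty$, $w_\lambda$ is bounded in $C^2$ and $\limsup\|w_\lambda\|_{H^2}\leq CR^{-1}$. Also $w_\lambda\to0$ in $C^{1,\omega}$, because $\omega(r)/r\to\infty$ as $r\to0$.

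Apply Lemma \ref{stab} with $k=2$, $r=1/\lambda$ and $m(\xi)=|\xi|^2(\chi(\xi/Q)-\chi(Q\xi))$. Here $Q$ is so large that $m(\xi)=|\xi|^2$ near all the vectors $D\bar X^{-T}e'$. Since $\hat w_\lambda$ concentrates at $\pm\lambda e'$, we get, uniformly in $b$ and $t$,
$$\lambda^2m(D/\lambda)\theta\,(X(t,b),t)=\psi(b)\,|D\bar X(t,b)^{-T}e'|^2\cos\big(\lambda e'\cdot b-\bar\Phi_b(t,e')\big)+o(1),$$
where $\bar\Phi_b$ is the exact phase at $b$. For $\lambda$ large and $t\in I$, the norm of the right side in $L^2(U)$ is at least $R/2$.

On the other hand, $\lambda^2m(D/\lambda)\theta$ is the convolution of $-\Delta\theta$ with a Schwartz kernel at scale $1/\lambda$, whose $L^1$ norm is bounded by an absolute constant. The flow preserves area, and $X(t,U)\subset\frac34B$. So the norm of the left side in $L^2(U)$ is at most $C\|\Delta\theta(t)\|_{L^2(B)}+o(1)$, with $C$ absolute. Here the tail of the kernel is estimated using $\|\theta\|_2$. Taking $R$ large and then $\lambda$ large gives the second inequality in \eqref{large}. The first is preserved because $w_\lambda\to0$ in $L^2$.
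\end{proof}

\subsection{Non existence}

\begin{proof}[Proof of Theorem \ref{generic}]
Let $\mathcal D_T$ be the closure of $\mathcal S_T$ in $Y$. It is a complete metric space. Fix a ball $B$ with rational centre and radius, and an integer $n\geq2$. By Theorem \ref{inflation}, the data $\bar\theta_0\in\mathcal S_T$ whose solutions satisfy \eqref{large} with $M=n$ on $[T/n,T]$ are dense in $\mathcal D_T$.

Each such $\bar\theta_0$ has an open neighbourhood in $\mathcal D_T$ on which two things hold. First, all weak solutions satisfy the same inequalities, by the first paragraph of the preceding proof. Second,
$$e^{LT}\|\theta_0-\bar\theta_0\|_2<1/n,\qquad\text{where }L=\sup_t\|\nabla\bar\theta(t)\|_\infty .$$
The union $\mathcal U_{B,n}$ of these neighbourhoods is open and dense. By Baire's theorem, $\bigcap_{B,n}\mathcal U_{B,n}$ is a dense $G_\delta$ set. Its elements have exactly one weak solution, by Lemma \ref{ws}(b). For that solution, the norms in \eqref{large} are infinite for every ball and every $t\in(0,T]$.
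\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The exceptional set in Theorem \ref{generic} is meagre in $\mathcal D_T$, and hence in $Y$. Discard its union over all rational $T$. If the $C^{1,1/2}$ solution with datum $\theta_0\in Y$ exists on $[0,T]$, then $\theta_0\in\mathcal D_T$ by Lemma \ref{stab}. So for the remaining data, the conclusion of Theorem \ref{generic} holds for every rational $T$ below the lifespan.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $k\geq1$]
Apply Theorem \ref{generic} with $Y$ equal to the closure of $H^\infty$ in $H^{k+1}\cap C^{k,\omega}$, and note that $0\in\mathcal S_T$.
\end{proof}

\section{Non existence in $C^0$}

In this section points of $\R^2$ are written $a=(y,z)$. The solutions will be analytic in $y$ and rough in $z$.

\subsection{Estimates on the velocity field}

For a complex valued function $f$ and $q\in\R$, define
$$O_f(a,r)=\inf_{c\in\C}\Big(\frac1{\pi r^2}\int_{B(a,r)}|f-c|^2\Big)^{1/2},$$
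$$[f]=\sup_a\int_0^\infty O_f(a,r)\frac{dr}r,\qquad[f]_q=\lim_{\varrho\to0}\ \sup_{y\in\R,\ |z-q|<\varrho}\ \int_0^\varrho O_f((y,z),r)\frac{dr}r .$$
Let $\cA$ be the space of $f\in L^2\cap L^\infty$ with $[f]<\infty$. Given $q\in\R$ and $Q\geq0$, we equip it with the norm
\begin{equation}\label{norm}
\|f\|_\cA=\|f\|_2+\|f\|_\infty+[f]+Q[f]_q .
\end{equation}
These norms are equivalent, since $[f]_q\leq[f]$. The last term will let us follow small jumps near the line $z=q$. \emph{All constants below are independent of $q$ and $Q$.} Translations in $y$ are isometries. The inequality $O_{fg}\leq\|f\|_\infty O_g+\|g\|_\infty O_f$ makes $\cA$ a Banach algebra.

The averages of $f$ on $B(a,r)$ and $B(a,2r)$ differ by at most $CO_f(a,2r)$. Hence for $f\in\cA$ they converge at every point as $r\to0$, and we let $f(a)$ be the limit. Evaluation at a point is then a bounded multiplicative functional. Telescoping the averages gives $\|f\|_\infty\leq C([f]+\|f\|_2)$ and
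$$|f(a)-f(a')|\leq C\int_0^{4|a-a'|}\big(O_f(a,r)+O_f(a',r)\big)\frac{dr}r .$$
In particular,
\begin{equation}\label{jump}
\limsup_{z,z'\to q}\ \sup_y|f(y,z)-f(y,z')|\leq C[f]_q .
\end{equation}

Let $h:\R^2\to\C$ be Lipschitz, with small gradient $P=\nabla h$. Set $Z(y,z)=(y,z+h(y,z))$ and $\cJ=1+P_2$. Using the holomorphic extension of $\cK$, define
$$T_Pf(a)=\lim_{\eps\to0}\int_{|a-b|>\eps}k_P(a,b)f(b)\,db,\qquad k_P(a,b)=\cK(Z(a)-Z(b))\,\cJ(b).$$
We need Calder\'on's theorem on commutators \cite{Cal} (see also \cite{CMM}). If $h:\R\to\C$ is Lipschitz and $n\geq0$, then the singular integral with kernel $(h(s)-h(s'))^n/(s-s')^{n+1}$ converges almost everywhere for $f\in L^2(\R)$. Its maximal operator has norm at most $C^{n+1}\|h'\|_\infty^n$ on $L^2(\R)$.

\begin{lemma}\label{operator}
There is $\delta_0\in(0,\frac12)$ such that, on the gradients with $\|P\|_\infty<\delta_0$, the map $P\mapsto T_P$ is bounded and holomorphic with values in the operators from $\cA$ to $\cA^2$. Moreover, $[T_Pf]_q\leq C[f]_q$. If $h$ is real, then
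\begin{equation}\label{real}
T_Pf=v[f\circ Z^{-1}]\circ Z .
\end{equation}
\end{lemma}

\begin{proof}
With $e=(a-b)/|a-b|$, expand
$$\cK(Z(a)-Z(b))=\sum_{n\geq0}\frac{\partial_2^n\cK(e)}{n!\,|a-b|^2}\Big(\frac{h(a)-h(b)}{|a-b|}\Big)^n .$$
The coefficient $\partial_2^n\cK(e)/n!$ has parity $(-1)^{n+1}$ and is bounded by $C^{n+1}$. In polar coordinates around $a$, the $n$-th term is therefore an average over directions of one-dimensional commutators. By Calder\'on's theorem, $T_P$ is a power series in $P$ that converges in the operator norm of $L^2$ when $\|P\|_\infty$ is small.

Let $h$ be real, and change variables by $Z$. For almost every $a$, the map $Z$ is differentiable at $a$ and $Z(a)$ is a Lebesgue point of $f\circ Z^{-1}$. Then $Z(B(a,\eps))$ is an ellipse centred at $Z(a)$, up to a set of area $o(\eps^2)$ at distance comparable to $\eps$. Since $\cK$ is odd, this truncation gives the usual principal value. This proves \eqref{real}.

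The oscillation estimate follows the classical argument for singular integrals on Campanato spaces (see Peetre \cite{Pee}). Let $B=B(a_0,r)$. For $a\in B$ and $b\notin2B$ we have $|k_P(a,b)-k_P(a_0,b)|\leq Cr|a_0-b|^{-3}$. We claim that
$$T_P1_{2B}(a)+\int_{\R^2\setminus2B}\big(k_P(a,b)-k_P(a_0,b)\big)db$$
is constant on $B$. For real $h$ this follows from \eqref{real}, because $v[1_{B(0,R)}]\to0$ locally uniformly as $R\to\infty$. The expression is holomorphic in $P$ with values in $L^2(B)$. So the claim extends to complex $h$ by analytic continuation.

Let $c$ be the average of $f$ on $2B$. By the claim, $T_Pf$ equals on $B$ a constant plus
$$T_P\big((f-c)1_{2B}\big)(a)+\int_{\R^2\setminus2B}\big(k_P(a,b)-k_P(a_0,b)\big)(f(b)-c)\,db .$$
Use the $L^2$ bound on the first term, and split the second into dyadic annuli. The average of $|f-c|$ on $2^jB$ is at most $C\sum_{1\leq i\leq j}O_f(a_0,2^ir)$. We obtain
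\begin{equation}\label{osc}
O_{T_Pf}(a_0,r)\leq C\sum_{j\geq1}2^{-j}O_f(a_0,2^jr).
\end{equation}
Thus $[T_Pf]\leq C[f]$ and, by dominated convergence in $j$, $[T_Pf]_q\leq C[f]_q$. So $T_P$ is bounded on $\cA$.

Finally, apply Cauchy's formula to $\zeta\mapsto T_{\zeta P}f\in L^2$. By Minkowski's inequality, the term of degree $n$ in $P$ satisfies \eqref{osc} and the $L^2$ bound with an extra factor $(C\|P\|_\infty)^n$. For $\delta_0$ small, the power series therefore converges in the operator norm of $\cA$.
\end{proof}

\subsection{Solutions that are analytic in one direction}

For $0<\rho\leq1$, let $\cA_\rho$ consist of those $f\in\cA$ for which $s\mapsto f(\cdot+s,\cdot)$ extends from $(-\rho,\rho)$ to a bounded holomorphic $\cA$-valued function on the disc $|s|<\rho$. Let $|f|_\rho$ be its supremum norm. Then
$$|\partial_yf|_{\rho'}\leq\frac{|f|_\rho}{\rho-\rho'}\qquad\text{for }\rho'<\rho .$$
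For each $z$, the function $f(\cdot,z)$ is holomorphic and bounded by $|f|_\rho$ on the strip $|\mathrm{Im}\,y|<\rho$.

We use the abstract Cauchy--Kowalevski theorem of Nirenberg and Nishida \cite{Nis}, in the following form. Let $(E_\rho)_{0<\rho\leq1}$ be Banach spaces with $E_\rho\subset E_{\rho'}$ and $|\cdot|_{\rho'}\leq|\cdot|_\rho$ for $\rho'<\rho$, and let $U_0\in E_1$. Suppose that $\mathcal F$ maps the ball $|U-U_0|_\rho<\delta$ into $E_{\rho'}$, with
\begin{equation}\label{CK}
|\mathcal F(U)|_{\rho'}\leq\frac{C}{\rho-\rho'},\qquad|\mathcal F(U)-\mathcal F(U')|_{\rho'}\leq\frac{C|U-U'|_\rho}{\rho-\rho'} .
\end{equation}
Then there is $c=c(C,\delta)>0$ such that $\partial_tU=\mathcal F(U)$, $U(0)=U_0$, has a unique solution that is $C^1$ with values in this ball of $E_\rho$ for $0\leq t<c(1-\rho)$, for every $\rho<1$.

\begin{lemma}\label{exist}
For every $R$ there are $T_0,C>0$ with the following property. If $\theta_0$ is real and $|\theta_0|_1\leq R$, then \eqref{SQG} has a weak solution $\theta=\Theta\circ Z^{-1}$ on $[0,T_0]$, where $Z=(y,z+h(y,z,t))$ is bi-Lipschitz and $h(0)=0$. With $u=v\circ Z$, it satisfies
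\begin{equation}\label{bounds}
\partial_t\Theta+u_1\partial_y\Theta=0,\qquad|\Theta(t)|_{1/2}+|u(t)|_{1/2}\leq C,\qquad|u(t)-u(0)|_{1/2}\leq Ct .
\end{equation}
The functions $\Theta,h,u$ are the same for all $(q,Q)$ for which $|\theta_0|_1\leq R$. If also $\partial_z\theta_0\in\cA_1$, then $\|\nabla\theta(t)\|_\infty\leq C(1+|\partial_z\theta_0|_1)$.
\end{lemma}

\begin{proof}
Let $E$ be the closed subspace of $\cA^3$ formed by the pairs $U=(\Theta,P)$ with $\operatorname{curl}P=0$. Define $E_\rho$ in the same way as $\cA_\rho$. For $\|P\|_\infty<\delta_0$ put
$$u=T_P\Theta,\qquad\mathcal G=(u_2-P_1u_1,\ -\cJ u_1).$$
The field $\mathcal G$ is curl-free. Indeed, for real $P$ we have $\mathcal G^\perp=\cJ\,(DZ)^{-1}u$. This has zero divergence, by \eqref{real} and a change of variables in $\dv v=0$. The complex case follows by analytic continuation.

Consider the system
\begin{equation}\label{system}
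\partial_t\Theta=-u_1\partial_y\Theta,\qquad\partial_tP=\partial_y\mathcal G,\qquad U(0)=(\theta_0,0).
\end{equation}
By Lemma \ref{operator}, $u$ and $\mathcal G$ are holomorphic functions of $U\in E$, bounded when $\|\Theta\|_\cA\leq R+1$ and $\|P\|_\cA<\delta_0$. They commute with translations in $y$, so they act on each $E_\rho$ with the same bounds. Hence the right side $\mathcal F(U)$ of \eqref{system} satisfies \eqref{CK} with $\delta=\delta_0/2$. We obtain a solution, bounded in $E_{3/4}$, on an interval $[0,T_0]$. It is real by uniqueness. Since $|\partial_tU|_{1/2}\leq C$, it satisfies \eqref{bounds}.

Set $h=\int_0^t\mathcal G_1$. As $\mathcal G$ is curl-free, $\nabla h=P$. So $Z$ is bi-Lipschitz, and for $\theta=\Theta\circ Z^{-1}$ we have $u=v[\theta]\circ Z$. From \eqref{system},
$$\partial_t(\cJ\Theta^i)+\partial_y(\cJ u_1\Theta^i)=0\quad(i=1,2),\qquad(\partial_t+u_1\partial_y)Z=u .$$
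Thus $\|\theta\|_2^2=\int\cJ\Theta^2$ is constant. For a test function $\zeta$,
$$\frac d{dt}\int\theta\zeta=\frac d{dt}\int\cJ\Theta\,\zeta\circ Z=\int\cJ\Theta\,u\cdot(\nabla\zeta)\circ Z=\int\theta\,v\cdot\nabla\zeta .$$
So $\theta$ is a weak solution.

The difference $W$ of two such solutions $U,U'$ solves $\partial_tW=\mathcal M(t)W$, where $\mathcal M=\int_0^1d\mathcal F(U'+sW)ds$. This operator has norm at most $C/(\rho-\rho')$ from $E_\rho$ to $E_{\rho'}$ for $\rho\leq\frac12$. Expand $W$ in iterated integrals, and estimate the $n$-th one using $n$ equal steps between the radii $\frac12$ and $\frac14$. Its norm is at most $(4Cnt)^n/n!\leq(4eCt)^n$. After reducing $T_0$,
$$|W(t)|_{1/4}\leq2|W(0)|_{1/2}.$$
Use this with $Q=0$. It shows that the solution does not depend on $(q,Q)$. Applied to $U$ and its translates in $z$, it gives $\|\partial_z\Theta\|_\infty\leq2|\partial_z\theta_0|_1$. Since $\partial_y\Theta$ and $DZ^{-1}$ are bounded, the last assertion follows.
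\end{proof}

\subsection{The initial conditions}

Let $\omega$ be a modulus that is not Dini. Let $H$ be the Hilbert transform, with symbol $-i\operatorname{sgn}\xi$. Fix an odd function $\psi\in C_c^\infty(\R)$, supported in $\frac12<|z|<1$, with $H\psi(0)=1$.

Enumerate the rationals as $q_1,q_2,\dots$, and let $m(1),m(2),\dots$ take each positive integer value infinitely often. We will choose inductively an increasing sequence of integers $J_n\geq4n+4$. Put
$$z_n=q_{m(n)}+2^{-n},\qquad z_n'=z_n+2^{-J_n/2}.$$
Since $\omega$ is not Dini, there are finitely many numbers $\sigma_{n,j}\in[0,\omega_j]$, $j\geq J_n$, with $\sum_j\sigma_{n,j}=1$. The $n$-th jet is
$$F_n(z)=\sum_j\sigma_{n,j}\,\psi(2^j(z-z_n)).$$
It is supported in $|z-z_n|<2^{-J_n}$, and
\begin{equation}\label{jet}
\|F_n\|_2\leq C2^{-J_n/2},\qquad HF_n(z_n)=1,\qquad|HF_n(z_n')|\leq C2^{-J_n/2}.
\end{equation}
The jets accumulating at $q_m$ form $F^m=\sum_{m(n)=m}F_n$. With $G(y)=e^{-y^2}$, our datum is
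$$\theta_0(y,z)=G(y)f(z),\qquad f(z)=\beta e^{-z^2}+\sum_{m\geq1}2^{-m}F^m(z).$$
The number $\beta\in[1,2]$ is chosen last, outside a countable set, so that $f(q_m)\neq0$ for all $m$. Let $\theta_0^n$ be the smooth function obtained by keeping only the first $n$ jets.

\begin{lemma}\label{data}
We have $\theta_0\in L^2\cap C^{0,\omega}$. There is $R$, independent of $m$, $n$, $\beta$ and the choice of the jets, such that $|\theta_0|_1\leq R$ and $|\theta^n_0|_1\leq R$ when $(q,Q)=(q_m,2^m)$ in \eqref{norm}.
\end{lemma}

\begin{proof}
Each bump $\sigma_{n,j}\psi(2^j(z-z_n))$ varies by at most $C\omega_j\min(1,2^jr)\leq C\omega(r)$ over a distance $r$. The bumps that make up $F^m$ have disjoint supports. So $F^m$ is bounded in $L^2\cap C^{0,\omega}$, uniformly in $m$. This proves the first assertion.

Regard functions of $z$ as functions on $\R^2$. We have $O_\psi((y,z),r)\leq C\min(r,r^{-1/2})$, and this oscillation vanishes for $r<|z|-1$. Its integral against $dr/r$ is thus at most $C(1+|z|)^{-1/2}$. By scaling and $\sum_j\sigma_{n,j}=1$,
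$$[F^m]\leq C\sup_z\sum_{m(n)=m}\big(1+2^{J_n}|z-z_n|\big)^{-1/2}\leq C .$$
For the last inequality, note that at most one index in the sum has $|z-z_n|<2^{-n-2}$, and that every other index contributes at most $2^{-n}$.

It follows that $g\mapsto g(y)F^m(z)$ is uniformly bounded from $L^2\cap W^{1,\infty}(\R)$ to $\cA$ with $Q=0$. To see this, use the product inequality for $r\leq1$ and the $L^2$ norm for $r\geq1$. Hence $|GF^m|_1\leq C$ when $Q=0$.

If $m'\neq m$, then $F^{m'}$ is smooth near $q_m$, so $[G(\cdot+s)F^{m'}]_{q_m}=0$. The same is true of the Gaussian term. Only $2^{-m}GF^m$ contributes to the seminorm $[\,\cdot\,]_{q_m}$, and this compensates the factor $Q=2^m$. The same estimates apply to $\theta_0^n$.
\end{proof}

Lemma \ref{exist} now gives solutions $\theta$ and $\theta^n$ on an interval $[0,T_0]$ that does not depend on the choice of the jets. It also gives $\|\nabla\theta^n\|_\infty\leq L_n$, where $L_n\geq1$ depends only on the first $n$ jets and not on $\beta$. We choose each $J_n$ so large that
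\begin{equation}\label{choice}
J_n\geq nL_{n-1},\qquad2^{-J_n/2}\sum_{n'<n}\|\nabla v[GF_{n'}]\|_\infty\leq\frac1n .
\end{equation}

\begin{lemma}\label{shear}
Fix $m$. As $n\to\infty$ with $m(n)=m$,
$$v_1[\theta_0](y,z_n)-v_1[\theta_0](y,z_n')\longrightarrow2^{-m}G(y)\qquad\text{uniformly in }y .$$
\end{lemma}

\begin{proof}
We have $[\theta_0-2^{-m}GF^m]_{q_m}=0$. By Lemma \ref{operator} and \eqref{jump}, this part of $\theta_0$ does not contribute to the limit. It remains to consider the jets $F_{n'}$ with $m(n')=m$.

The jets with $n'<n$ contribute at most $1/n$, by \eqref{choice}. A jet with $n'>n$ lies at distance at least $2^{-n-2}$ from both lines. By the Cauchy--Schwarz inequality, it contributes at most $C2^n\|GF_{n'}\|_2\leq C2^{-n'}$. For $n'=n$, recall that the symbol of $v_1$ is $-i\xi_2/|\xi|$. Therefore
$$\|v_1[GF_n]-G\,HF_n\|_\infty\leq\iint|\hat G(\xi)|\,|\hat\psi(\zeta)|\Big(1-\frac{|\zeta|}{\sqrt{4^{-J_n}\xi^2+\zeta^2}}\Big)d\xi\,d\zeta\longrightarrow0 .$$
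We conclude by \eqref{jet}.
\end{proof}

\subsection{Loss of continuity}

\begin{proof}[Proof of Theorem \ref{main} for $k=0$]
By \eqref{jet} and \eqref{choice},
$$e^{L_nT_0}\|\theta_0-\theta_0^n\|_2\leq Ce^{L_nT_0}2^{-J_{n+1}/2}\longrightarrow0 .$$
So, by Lemma \ref{ws}(b), $\theta=\Theta\circ Z^{-1}$ is the only weak solution with datum $\theta_0$, on $[0,T_0]$ and on every shorter interval.

Fix $m$. All limits below are taken as $n\to\infty$ with $m(n)=m$, and the constants do not depend on $m$. The last bound in \eqref{bounds}, with $(q,Q)=(q_m,2^m)$, gives $[u_1(t)-u_1(0)]_{q_m}\leq C2^{-m}t$. Put
$$d_n(y,t)=u_1(y,z_n,t)-u_1(y,z_n',t).$$
These functions are uniformly bounded. By \eqref{jump} and Lemma \ref{shear},
\begin{equation}\label{dn}
\limsup_n\ \sup_y|d_n(y,t)-2^{-m}G(y)|\leq C2^{-m}t .
\end{equation}

The transport equation in \eqref{bounds} holds in $\cA$, and hence classically on every horizontal line. Therefore $\Theta=f(z)\Gamma$, where
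$$\partial_t\Gamma+u_1\partial_y\Gamma=0,\qquad\Gamma(y,z,0)=G(y).$$
Since $u_1$ and $\partial_yu_1$ are bounded, $|\partial_y\Gamma-G'(y)|\leq Ct$. The difference $D_n=\Gamma(\cdot,z_n,\cdot)-\Gamma(\cdot,z_n',\cdot)$ vanishes at $t=0$ and solves
$$\partial_tD_n+u_1(y,z_n,t)\,\partial_yD_n=-d_n\,\partial_y\Gamma(y,z_n',t).$$
Integrate along the characteristic that reaches $y=1$ at time $t$. It stays within $Ct$ of $1$. By \eqref{dn} and Fatou's lemma,
$$\limsup_n\big|D_n(1,t)+2^{-m}t\,G(1)G'(1)\big|\leq C2^{-m}t^2 .$$
Since $G(1)G'(1)\neq0$, there is $T_1\in(0,T_0]$, independent of $m$, such that $\liminf_n|D_n(1,t)|>0$ for $0<t\leq T_1$.

Fix such a time $t$, and set $W_n(y)=\Theta(y,z_n,t)-\Theta(y,z_n',t)$. As $f$ is continuous and $f(q_m)\neq0$,
\begin{equation}\label{final}
\liminf_n|W_n(1)|>0 .
\end{equation}

Suppose that $\theta(t)$ agrees almost everywhere with a continuous function on some ball. Since $Z$ is bi-Lipschitz, the same holds for $\Theta(t)$ on an open set. On that set the pointwise values of $\Theta(t)$ are those of the continuous function. The set contains a segment $I\times\{q_m\}$ for some $m$, and for this $m$ we get $W_n\to0$ on $I$. But the $W_n$ are holomorphic and uniformly bounded on the strip $|\mathrm{Im}\,y|<\frac12$. By Vitali's theorem $W_n(1)\to0$, which contradicts \eqref{final}. Thus $\theta(t)$ is nowhere $C^0$ for every $t\in(0,T_1]$.

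Finally, replace $\theta$ by $\eps\theta(x,\eps t)$, which solves \eqref{SQG} with datum $\eps\theta_0$. For $\eps$ small, this datum has norm at most $c_0$ in $L^2\cap C^{0,\omega}$, and $T_1/\eps\geq T$.
\end{proof}

\end{document}
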